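\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title[Vanishing Legendrian Hofer metrics in tight manifolds]{Vanishing Shelukhin--Chekanov--Hofer metrics\\ in tight contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every odd dimension at least $7$ we construct a tight contact manifold containing a closed Legendrian whose Shelukhin--Chekanov--Hofer pseudo-metric vanishes, and another whose metric is non-degenerate. This answers two questions of Nakamura. The main ingredient is a closed exact Lagrangian in the symplectization of a closed weakly fillable contact manifold, in every odd dimension at least $5$. Its existence answers a question of Cant and disproves Shelukhin's conjecture that tight contact manifolds are of displacement type. We also prove Nakamura's conjecture on Legendrian lifts.
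\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\alpha)$ be a contact manifold with a contact form. The Shelukhin--Chekanov--Hofer pseudo-metric on an isotopy class of closed Legendrians is
\[
d_\alpha(\Lambda_0,\Lambda_1)=\inf_H\int_0^1\max_M|H_t|\,dt,
\]
where $H$ ranges over compactly supported contact Hamiltonians whose time-one map takes $\Lambda_0$ to $\Lambda_1$. Rosen and Zhang \cite{RZ} proved that on the class of a connected Legendrian, $d_\alpha$ is either non-degenerate or identically zero.

\subsection*{Previous results}
The metric is non-degenerate for orderable classes (Hedicke \cite{Hed}), and whenever $M$ is closed (Dimitroglou Rizell and Sullivan \cite{DRS}).

Nakamura \cite{Nak} proved the following vanishing theorem, based on an argument of Sikorav \cite{Che00}. Cant \cite{Cant} found similar examples independently.

\begin{quote}
\textbf{(N)} \emph{Let $(X,d\lambda)$ have complete Liouville flow, and let $L\subset X$ be a closed exact Lagrangian which is Hamiltonian isotopic to a Lagrangian disjoint from $L$. Then $d_{dz+\lambda}$ vanishes on the class of the Legendrian lift of $L$ to $X\times\R$.}
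\end{quote}

This applies to every closed exact Lagrangian in a symplectization, since the Liouville flow displaces it through exact Lagrangians. Such Lagrangians were constructed by Muller \cite{Mul} in an exotic $\R^6$, and by Murphy \cite{Mur13} in symplectizations of overtwisted manifolds of dimension at least $5$. The strongest vanishing result so far is due to del Pino and Nakamura \cite{dPN}: an open connected contact manifold that is overtwisted at infinity has a contact form for which $d_\alpha$ vanishes on \emph{all} classes of closed Legendrians.

To my knowledge, the following problems have remained open.
\begin{enumerate}
\item Can $d_\alpha$ vanish in a tight contact manifold? \cite[Question 1]{Nak}
\item Can one $(M,\alpha)$ have both a vanishing and a non-degenerate class? \cite[Question 2]{Nak}
\item Can the symplectization of a tight contact manifold contain a closed exact Lagrangian? \cite[Question 2]{Cant}
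\item Does vanishing of the Chekanov--Hofer metric of a closed exact Lagrangian always imply vanishing for its Legendrian lift? This is conjectured in \cite{Nak}.
\end{enumerate}

\subsection*{New results}
The answer to all four is yes.

\begin{mainthm}\label{A}
For every $n\ge3$ there is a connected exact symplectic manifold $(X^{2n},d\lambda)$ with complete Liouville flow whose contactization $(M,\alpha)=(X\times\R,\,dz+\lambda)$ has the following properties.
\begin{enumerate}
\item[(i)] $M$ is tight.
\item[(ii)] $M$ contains a Legendrian $S^2\times T^{n-2}$ on whose isotopy class $d_\alpha$ vanishes identically.
\item[(iii)] On the isotopy class of the standard Legendrian unknot, $d_\beta$ is non-degenerate for every contact form $\beta$ defining $\ker\alpha$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
For every $n\ge2$ there is a closed weakly fillable, hence tight, contact manifold of dimension $2n+1$ whose symplectization contains a closed embedded exact Lagrangian $S^2\times T^{n-1}$.
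\end{mainthm}

Shelukhin \cite{She} calls a closed contact manifold \emph{of displacement type} if every totally rational Lagrangian in its symplectization has displacement energy at least its rationality constant. He conjectures that all tight contact manifolds have this property. A closed exact Lagrangian in a symplectization has rationality constant $+\infty$ and is displaceable. Thus Theorem \ref{B} disproves the conjecture in every odd dimension at least $5$.

\begin{mainthm}\label{C}
Let $(X,d\lambda)$ be any exact symplectic manifold, and let $L\subset X$ be a closed exact Lagrangian whose Chekanov--Hofer pseudo-metric vanishes identically. Then $d_{dz+\lambda}$ vanishes identically on the class of any Legendrian lift of $L$.
\end{mainthm}

We do not settle (1) and (2) in dimensions $3$ and $5$, or (3) in dimension $3$.

Theorems \ref{A} and \ref{B} come from one explicit contact $5$-manifold $Y$. Adding a small magnetic term to the symplectic form gives a weak filling of $Y$. On the other hand, a symmetry of $Y$ carries a fillable Legendrian link to a link with a loose component. As in \cite{Mur13}, we then close up a filling with a Lagrangian cap. The resulting Lagrangian contains a sphere on which the magnetic term is non-trivial, which is why the weak filling does not obstruct it.

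\section{Conventions and quoted results}

Contact structures are cooriented, and \emph{tight} means not overtwisted in the sense of \cite{BEM}. Hamiltonian vector fields satisfy $\iota_{X_H}\omega=-dH$. The symplectization of $(M,\alpha)$ is $SM=(0,\infty)\times M$ with Liouville form $r\alpha$. On $\C$ we use $\lambda_\C=\frac12|w|^2\,d\arg w$, and on $\C^m$ the sum of these forms, also written $\lambda_\C$.

A \emph{filling} of a closed Legendrian $\Lambda\subset M$ is an embedded Lagrangian $F\subset SM$ without boundary which is the union of a compact set and a cylinder $[r_0,\infty)\times\Lambda$, and on which $r\alpha$ has a compactly supported primitive. We describe its topology by that of its compact part.

A \emph{weak filling} of a closed contact manifold $(V^{2n+1},\ker\alpha)$ is a compact symplectic manifold $(W,\omega)$ with oriented boundary $V$ such that $\alpha\wedge(\omega|_{TV}+s\,d\alpha)^n>0$ for all $s\ge0$ \cite{MNW}.

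We use the following known facts.

\smallskip\noindent
\textbf{(F1)} A weakly fillable closed contact manifold is tight \cite{SSZ}. Our weak fillings have $c_1=0$ on $\pi_2$, so the semipositive case \cite{MNW,BEM} suffices.

\smallskip\noindent
\textbf{(F2)} The standard constructions of fillings \cite{Cha,EHK,DR,BST} are as follows.
\begin{enumerate}
\item[(a)] The standard unknot in $J^1(\text{open ball})$ is filled by a ball. Its front is the flying saucer: two disjoint sheets joined along a cusp edge.
\item[(b)] If $\Lambda$ has a filling $F$, then every Legendrian isotopic to $\Lambda$ has a filling diffeomorphic to $F$.
\item[(c)] An ambient $0$-surgery on $\Lambda$ along a framed isotropic arc changes $\Lambda$ only near the arc, and the result is filled by $F$ with a $1$-handle attached. In dimension $5$, a half twist of the framing reverses the orientation with which one end of the handle is attached.
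\item[(d)] In dimension $3$, the surgery in (c) replaces two facing cusps $\succ\ \prec$ of a front by two parallel strands. Its inverse is called \emph{pinching}. The local cobordism can be multiplied by the zero section of $T^*S^1$. Thus the same move along a circle attaches $S^1\times(\text{$1$-handle})$ to a filling.
\end{enumerate}

\smallskip\noindent
\textbf{(F3)} Suppose that in some open set a Legendrian surface has the form
\[
\gamma\times(\text{zero section})\subset B\times T^*S^1,
\]
where $\gamma$ is an arc with a zigzag front in a box $B$ in standard $\R^3$. Then that open set contains a loose chart \cite{Mur12}. Murphy's size condition holds because the cotangent fibres are unbounded.

\smallskip\noindent
\textbf{(F4)} (Eliashberg--Murphy \cite[Theorem 2.3]{EM}, in dimension $6$.) Let $X^6$ be a simply connected Liouville manifold with a negative end. Let $f:\R^3\to X$ be a proper self-transverse Lagrangian immersion which, outside a compact set, is the negative cylinder over a loose Legendrian sphere. Suppose that $f$ has a finite even number of double points and that $X\setminus f(\R^3)$ has infinite Gromov width. Then there is a Lagrangian embedding that agrees with $f$ outside a compact set.

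\smallskip
We also use Gromov's $h$-principle for Lagrangian immersions \cite{EMi}, and the basic transversality, monotonicity and compactness theory of holomorphic curves \cite{MS,Sik}.

\section{The manifold $Y$ and its weak filling}

Write $T^*S^2=\{(q,p)\in\R^3\times\R^3:|q|=1,\ q\cdot p=0\}$ and $\lambda_0=p\cdot dq$. On $\{p\ne0\}$ the Hamiltonian $|p|$ generates the normalized geodesic flow
\[
g_t(q,p)=\Big(q\cos t+\frac{p}{|p|}\sin t,\ \ p\cos t-|p|\,q\sin t\Big).
\]
It preserves $\lambda_0$ and has period $2\pi$. With $x=(q,p)$, consider the two charts
\begin{align*}
E_1&=\{(x,t,\tau)\in T^*S^2\times\R/2\pi\Z\times\R:\ \tau>-|p|\},&\lambda&=\lambda_0+\tau\,dt,\\
E_2&=\{(x,w)\in T^*S^2\times\C:\ p\neq0\},&\lambda&=\lambda_0+\lambda_\C.
\end{align*}
Glue $E_1\cap\{p\ne0\}$ to $E_2\cap\{w\ne0\}$ by
\begin{equation}\label{glue}
(x,t,\tau)\longmapsto\big(g_{-t}x,\ \sqrt{2(\tau+|p|)}\,e^{it}\big).
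\end{equation}
This map pulls $\lambda_0+\lambda_\C$ back to $\lambda_0-|p|\,dt+(\tau+|p|)\,dt=\lambda_0+\tau\,dt$. We obtain an exact symplectic $6$-manifold $(E,d\lambda)$. It is the symplectic cut \cite{Ler} of the region $\{\tau\ge-|p|\}$ in $T^*(S^2\times S^1)$ minus its zero section.

The functions $|p|$ and $\tau$ are defined on all of $E$; on $E_2$ we have $\tau=\frac12|w|^2-|p|$. The Liouville flow is complete and multiplies both by $e^s$. Put
\[
\rho=\sqrt{|p|^2+\tau^2}>0,\qquad Y=\{\rho=1\},\qquad \alpha_Y=\lambda|_{TY}.
\]
Then $Y$ is a connected contact $5$-manifold and $E=SY$. It is closed, being a continuous image of the compact set $\{\rho=1,\ \tau\ge-|p|\}\subset T^*(S^2\times S^1)$. We also regard $Y$ as the quotient of $E$ by the Liouville flow.

\begin{lem}\label{pi1}
$Y$ is simply connected.
\end{lem}

\begin{proof}
The complement of $E_1$ has codimension $2$, so $\pi_1(E_1)=\Z$ surjects onto $\pi_1(E)$. A generator is $t\mapsto(g_tx,t,1)$ with $p\neq0$. In $E_2$ this is a circle in $\{x\}\times\C$, so it is contractible.
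\end{proof}

Although we will not use it, $Y$ is a model of the open book with page $T^*S^2$ whose monodromy is the inverse square of the Dehn twist; compare \cite{CDvK}. The next proof adapts the moment map argument from \cite{Sei}, which shows that the squared Dehn twist becomes trivial after a non-exact deformation.

Put $E^\eps=\{\rho>2\eps\}$. On $E^\eps\cap\{w=0\}$ we have $|p|=\rho/\sqrt2>\eps$. So a form on $T^*S^2$ supported in $\{|p|<\eps\}$, pulled back to $E_1\cap E^\eps$, extends by zero to $E^\eps$.

\begin{prop}\label{magnetic}
For every $\eps>0$ there is a closed $2$-form $\sigma$ on $T^*S^2$, compactly supported in $\{|p|<\eps\}$, with the following property. For all sufficiently small $\delta>0$, the form $\omega_\delta=d\lambda_0+\delta\sigma$ is symplectic, and there is a symplectic embedding
\[
j:(E^\eps,\ d\lambda+\delta\sigma)\longrightarrow(T^*S^2\times\C,\ \omega_\delta+d\lambda_\C).
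\]
On $\{|p|>\eps\}$ it is the identity in the chart $E_2$. For $R>2\eps$, the complement of $j(\{\rho>R\})$ is a compact domain with boundary $j(\{\rho=R\})$.
\end{prop}

\begin{proof}
On $\{p\ne0\}$ put $e=p/|p|$ and $\kappa=(q\times e)\cdot de$. This form is $SO(3)$-invariant, and $d\kappa$ is minus the pullback of the area form of $S^2$. Choose $\chi:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and supported in $[0,\eps)$. Then
\[
\sigma=d\big(\chi(|p|)\,\kappa\big)
\]
extends smoothly over the zero section. Take $\delta\le\eps$ so small that $\omega_\delta$ is symplectic.

On the generator of rotation about $\zeta\in\R^3$, the forms $\lambda_0$ and $\kappa$ take the values $\zeta\cdot(q\times p)$ and $\zeta\cdot q$. So the $SO(3)$-action has the equivariant $\omega_\delta$-moment map $\mu=q\times p+\delta\chi(|p|)\,q$. Its norm
\[
h=|\mu|=\sqrt{|p|^2+\delta^2\chi(|p|)^2}
\]
is positive and smooth \emph{everywhere}. The Hamiltonian flow $R_t$ of $h$ rotates $x$ through the angle $t$ about the axis $\mu(x)$. Hence it is $2\pi$-periodic and preserves $|p|$. It equals $g_t$ on $\{|p|\ge\eps\}$.

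On $E_1\cap E^\eps$ define
\[
j(x,t,\tau)=\big(R_{-t}x,\ \sqrt{2(\tau+h(x))}\,e^{it}\big).
\]
This map is injective, and
\[
j^*(\omega_\delta+d\lambda_\C)=\omega_\delta-dh\wedge dt+d(\tau+h)\wedge dt=d\lambda+\delta\sigma .
\]
On $\{|p|>\eps\}$ it agrees with \eqref{glue}, so it extends by the identity of $E_2$ to an embedding of $E^\eps$.

On the target define $\tau=\frac12|w|^2-h$ and $\rho=\sqrt{|p|^2+\tau^2}$. This $\rho$ is proper, and $j$ preserves $|p|$, $\tau$ and $\rho$. It remains to check that every target point with $\rho>2\eps$ lies in the image. This is clear if $|p|>\eps$. If $|p|\le\eps$, then $|\tau|>\sqrt3\,\eps$, while $\tau\ge-h\ge-\sqrt2\,\eps$. So $\tau>0$, and the point comes from $E_1$.
\end{proof}

\begin{cor}\label{Yweak}
$Y$ is weakly fillable.
\end{cor}

\begin{proof}
Take $\eps=1/4$ and $R=1$. We obtain a compact symplectic domain with boundary $Y$, whose form near $Y$ is $d\lambda+\delta\sigma$. For small $\delta$, it induces the contact orientation on $Y$, and $\alpha_Y\wedge((1+s)\,d\alpha_Y+\delta\sigma)^2>0$ for all $s\ge0$.
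\end{proof}

For small $\delta$ the form $\omega_\delta$ is a deformation of $d\lambda_0$, so its first Chern class vanishes.

\section{The products $Y\times\C^m$ are tight}

Put $Y_m=(Y\times\C^m,\ \alpha_m=\alpha_Y+\lambda_\C)$. The map $(r,y,w)\mapsto((r,y),\sqrt r\,w)$ identifies $SY_m$ with $(E\times\C^m,\lambda+\lambda_\C)$.

The next lemma combines known ideas: the branched covering trick of \cite{NP}, and the weak fillings of Bourgeois manifolds and branched covers in \cite{MNW,LMN,Gir}. We include a proof of the statement we need.

\begin{lem}\label{envelope}
Let $(V^{2n+1},\alpha)$, $n\ge1$, be closed and weakly fillable, and let $D\subset\C$ be any disc centred at $0$. Then $(V\times D,\ker(\alpha+\lambda_\C))$ embeds into a closed weakly fillable contact manifold of the same dimension.
\end{lem}

\begin{proof}
By Bourgeois \cite{Bou}, $V\times T^2$ has a contact structure that induces $\ker\alpha$ on each fibre $V\times\{b\}$. Write its contact form as $\beta=\alpha+a$, where $a$ vanishes on vectors tangent to $V$. Orient $T^2$ so that the contact orientation is the product orientation.

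We first normalize $\beta$ over a small disc with polar coordinates $(r,\vartheta)$. Let $X_f$ denote the contact vector field on $V$ with $\alpha(X_f)=f$. A base vector $\nu$ lifts to $\nu-X_{a(\nu)}\in\ker\beta$, and the resulting parallel transport acts by contactomorphisms of the fibres. Transport along radii gives a smooth family of contactomorphisms $\psi_b$ with $\psi_0=\mathrm{id}$. Extend the family from a smaller disc to $T^2$ by using $\psi_{\chi_0(b)b}$, where $\chi_0$ is a cutoff function.

Pull $\beta$ back by $(y,b)\mapsto(\psi_b(y),b)$, and rescale it so that it again restricts to $\alpha$ on the fibres. Near the central fibre it now annihilates $r\partial_r$, so
\[
\beta=\alpha+G\,r^2d\vartheta
\]
for a smooth function $G$. The contact condition is $r^{-1}\partial_r(Gr^2)>0$; in particular $G>0$. Replace $G$ by $(1-\chi_1(r))c+\chi_1(r)G$, where $0<c<\min G$, and $\chi_1$ is non-decreasing, zero near $0$, and one outside a small disc. This preserves the contact condition. So we may assume that $\beta=\alpha+cr^2d\vartheta$ near two chosen fibres.

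Let $\Sigma\to T^2$ be a $k$-fold cyclic cover, totally branched over the two chosen points. Near the branch points use polar coordinates in which the cover is $(r,\vartheta)\mapsto(r,k\vartheta)$. The pullback of $\beta$ is a smooth contact form on $V\times\Sigma$, equal to $\alpha+kc\,r^2d\vartheta$ over discs whose radius is independent of $k$. For large $k$ it therefore contains $V\times D$. Fix such a $k$ and again write the form as $\beta=\alpha+a$.

Let $(W,\omega)$ be a weak filling of $V$, and put $\eta=\omega|_{TV}$. Attach the collar $([0,1/\delta]\times V,\ \eta+d(s\alpha))$ and multiply the symplectic form by $\delta$. We may thus assume that $\omega|_{TV}=d\alpha+\delta\eta$, with $\eta$ fixed and $\delta$ as small as we like. Extend $a$ to a form $\tilde a$ on $W\times\Sigma$ that vanishes on $TW$, and put
\[
\Omega=\omega+d\tilde a+C\,\mathrm{vol}_\Sigma .
\]
It restricts to $\omega$ on each $W\times\{b\}$, so it is symplectic for large $C$. On the boundary, for $s\ge0$,
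\begin{align*}
\beta\wedge(\Omega+s\,d\beta)^{n+1}={}&\beta\wedge\big((1+s)\,d\beta+\delta\eta\big)^{n+1}\\
&+(n+1)\,C\,\alpha\wedge\big((1+s)\,d\alpha+\delta\eta\big)^n\wedge\mathrm{vol}_\Sigma .
\end{align*}
Both terms are positive when $\delta$ is small, independently of $s$ and $C$. So $(W\times\Sigma,\Omega)$ is a weak filling.
\end{proof}

\begin{cor}\label{tight}
Every relatively compact open subset of $Y_m$ embeds into a closed weakly fillable contact manifold of the same dimension. In particular $Y_m$ is tight.
\end{cor}

\begin{proof}
If an embedding $f$ satisfies $f^*\beta=g\alpha$ with $g>0$, then $(y,w)\mapsto(f(y),\sqrt{g(y)}\,w)$ pulls $\beta+\lambda_\C$ back to $g(\alpha+\lambda_\C)$. The first claim therefore follows by induction from Corollary \ref{Yweak} and Lemma \ref{envelope}. The second follows from (F1), since overtwisted discs are compact.
\end{proof}

\section{A closed exact Lagrangian in $SY$}

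\subsection{A symmetric configuration of spheres}
Normalizing $\tau=1$ identifies $\{\tau>0\}\subset Y$ with $(T^*S^2\times\R/2\pi\Z,\ dt+\lambda_0)$. Legendrians in this region have fronts in $S^2\times\R/2\pi\Z$. Consider the Legendrian spheres
\[
Q_\pm=\{p=0,\ t=\pm\pi/2\}.
\]
The slab $\mathcal S=\{\tau>0,\ -\pi/2<t<3\pi/2\}$ is contactomorphic to $J^1S^2$. It contains $Q_+$ and is disjoint from $Q_-$.

Normalizing $|p|=1$ in $E_2$ identifies $Y\setminus\{p=0\}$ with $\{|p|=1\}\times\C$. Let $q_0$ be the north pole, and let $e_\varphi$, $\varphi\in S^1$, be the unit vectors orthogonal to $q_0$. The map
\begin{equation}\label{spin}
S^1\times\R/2\pi\Z\times\C\longrightarrow Y,\qquad(\varphi,a,w)\longmapsto\big(g_a(q_0,e_\varphi),\,w\big)
\end{equation}
is an embedding, and it pulls the contact form back to $da+\lambda_\C$. For $w\ne0$, the image point has $E_1$-coordinates $(g_\theta(q_0,e_\varphi),t,\tau)$, where
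\begin{equation}\label{coords}
t=\arg w,\qquad\tau=\tfrac12|w|^2-1,\qquad\theta=a+t,\qquad da+\lambda_\C=d\theta+\tau\,dt .
\end{equation}
For $0\le\theta\le\pi$, the number $\theta$ is the colatitude of the base point.

Call an embedding $w:\R\to\C$ \emph{admissible} if $w(u)=u$ for large $|u|$ and $\int w^*\lambda_\C=0$. In that case $a(u)=-\int_{-\infty}^uw^*\lambda_\C$ has compact support, and \eqref{spin} maps $\{(\varphi,a(u),w(u))\}$ to an embedded Legendrian cylinder. In the normalization $\tau=1$, its two ends are punctured neighbourhoods of $p=0$ in the cotangent fibres
\[
\{q=q_0,\ t=0\}\qquad\text{and}\qquad\{q=-q_0,\ t=\pi\}.
\]
Adding the two missing points gives a smooth embedded Legendrian sphere $P_w$. It meets $\{p=0\}$ only in those two points, so it is disjoint from $Q_+\cup Q_-$. Let $P$ be the sphere given by $w(u)=u$.

\begin{lem}\label{isotopy}
Every $P_w$ is Legendrian isotopic to $P$ in $Y\setminus(Q_+\cup Q_-)$. There is a contactomorphism of $Y$ that preserves $P$ and exchanges $Q_+$ and $Q_-$.
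\end{lem}

\begin{proof}
By the smooth Schoenflies theorem, $w$ is joined to the real axis by a compactly supported isotopy of embeddings. Correct $\int w^*\lambda_\C$ along this isotopy by adding a suitable imaginary multiple of a bump function supported far out on the real axis. This gives an isotopy through admissible curves, and proves the first claim.

For the second, take the map $(q,p,t,\tau)\mapsto(-q,-p,t+\pi,\tau)$ on $E_1$ and the map $(x,w)\mapsto(x,-w)$ on $E_2$. They agree under \eqref{glue}, because $g_\pi(q,p)=(-q,-p)$. The resulting involution preserves $\lambda$ and $\rho$, preserves $P$, and exchanges $Q_\pm$.
\end{proof}

\subsection{A zigzag representative}
We choose a particular admissible curve. We describe it in the coordinates $(t,\tau)$ of \eqref{coords}, starting from the end $w=+\infty$. It lies in $\{\tau>0\}$.

On its first half, $\tau$ decreases strictly from $+\infty$. Initially $t=0$. Then $t$ decreases to a non-degenerate minimum $-1$, attained at $\tau=1$. Then $t$ increases to $\pi/2$. The second half is the mirror image of the first under $t\mapsto\pi-t$, joined smoothly. We take $dt\ne0$ away from the two ends and the two turning points, and require
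\[
\int\tau\,|dt|=\frac{2\pi}3\ \text{ as $t$ goes from $0$ to $-1$},\qquad
\int\tau\,|dt|=\frac\pi6\ \text{ as $t$ goes from $-1$ to $\frac\pi2$}.
\]
This is possible because the required mean of $\tau$ is greater than $1$ on the first piece, and between $0$ and $1$ on the second.

The curve is embedded in $\C$, since $t$ stays in $[-1,\pi+1]$, an interval of length less than $2\pi$. By $d\theta=-\tau\,dt$, the point $(\theta,t)$ moves along three monotone branches
\[
(0,0)\ \xrightarrow{\ b\ }\ (2\pi/3,\,-1)\ \xrightarrow{\ m\ }\ (\pi/3,\,\pi+1)\ \xrightarrow{\ c\ }\ (\pi,\pi).
\]
In particular $a=\theta-t$ returns to $0$, so the curve is admissible.

The branches meet in ordinary cusps. At equal heights $t$, the value of $\tau$ on $b$ is larger than on $m$, so $b$ and $m$ meet only at their cusp. The same holds for $m$ and $c$. Thus $P_w\subset\mathcal S$, and its front is obtained by rotating a zigzag about the polar axis.

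The front has cone points over the poles, where $P_w$ contains pieces of cotangent fibres. Remove them by a $C^\infty$-small rotationally symmetric Legendrian perturbation. Explicitly, near the north pole regard $\theta$ as a function of $y=1/\tau$. Add a small positive multiple of $y$, cut off in the region where $d\theta/dy>0$ already, and recover $t$ from $dt=-y\,d\theta$. Treat the south pole symmetrically. Call the resulting sphere $P'$; see Figure \ref{fig}. It is isotopic to $P$ in the complement of $Q_+\cup Q_-$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1.1,yscale=0.55]
\draw[dotted] (0,-2)--(0,4.5);
\draw[dotted] (6,-2)--(6,4.5);
\draw[thick] (0,0)..controls(2,0)and(3,-0.4)..(4,-1)
 ..controls(3,-0.4)and(3,3.54)..(2,4.14)
 ..controls(3,3.54)and(4,3.14)..(6,3.14);
\draw (0,1.57)--(6,1.57) node[right]{$Q_+$};
\draw (0,-1.57)--(6,-1.57) node[right]{$Q_-$};
\draw[dashed] (1.5,-0.1)--(1.5,1.57);
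\node at (0.8,-0.55){$b$};
\node at (3.25,2.4){$m$};
\node at (5,3.65){$c$};
\node[below] at (0,-2){$\theta=0$};
\node[below] at (6,-2){$\theta=\pi$};
\end{tikzpicture}
\caption{The fronts of $P'$ and $Q_\pm$ along a meridian. The dashed segment marks the pinch.}\label{fig}
\end{figure}

\begin{lem}\label{fill}
The link $P'\cup Q_+$ has a filling diffeomorphic to $S^2\times[0,1]$.
\end{lem}

\begin{proof}
All moves are rotationally symmetric and take place in $\mathcal S$. We describe them along a meridian. The front of $Q_+$ lies above $b$ and below $c$, and crosses $m$ once, transversally.

At $\theta=\pi/4$ the only strands are $b$ and $Q_+$. Pinch them there. To the left of the pinch we obtain a flying saucer over a northern cap.

To the right, the front runs from the cusp at $\theta=\pi/3$ down $m$, through the crossing, to the cusp at $\theta=2\pi/3$. It returns along $b$ to the new cusp, and continues along $Q_+$ through the crossing to the south pole. The triangle formed by the crossing, the cusp at $2\pi/3$ and the new cusp meets no other strand. So a Legendrian Reidemeister I move removes it. What remains is $c$ and one strand below $c$, joined at the cusp at $\theta=\pi/3$. This is a flying saucer over a southern cap.

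The two caps are disjoint, so by (F2a) the saucers have disjoint ball fillings. Reverse the Reidemeister move and the pinch, using (F2b) and (F2d). The resulting filling consists of two balls joined by $S^1\times[0,1]^2$ along equatorial annuli of their boundaries. It is therefore $S^2\times[0,1]$.
\end{proof}

\begin{cor}\label{loose}
$Y$ contains a loose Legendrian sphere $\Gamma$ with a filling $F$ diffeomorphic to $S^1\times S^2$ minus an open ball.
\end{cor}

\begin{proof}
By Lemmas \ref{isotopy} and \ref{fill} and by (F2b), each of the links
\[
P'\cup Q_+,\qquad P\cup Q_+,\qquad P\cup Q_-,\qquad P'\cup Q_-
\]
in turn is filled by $S^2\times[0,1]$. By (F3), $P'$ has a loose chart in $\mathcal S\cap\{\pi/6<\theta<5\pi/6\}$, and this set is disjoint from $Q_-$.

Join $P'$ to $Q_-$ by an ambient $0$-surgery along an isotropic arc lying over $\{\theta<\pi/6\}$. Choose the framing that makes the filling in (F2c) orientable. The result is a sphere with the same loose chart, and its filling has the stated topology.
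\end{proof}

\subsection{The cap}

\begin{prop}\label{closed}
$E=SY$ contains a closed embedded exact Lagrangian $S^1\times S^2$.
\end{prop}

\begin{proof}
The sphere $\Gamma$ bounds the orientable manifold $F$, so it is null-homologous. By Lemma \ref{pi1} and the Hurewicz theorem it is null-homotopic. Hence the negative cylinder over $\Gamma$ extends to a proper map $\R^3\to E$. Since $\pi_2(U(3))=0$, the differential on the cylinder extends to a Lagrangian monomorphism covering this map. Since $H^2_c(\R^3;\R)=0$, Gromov's relative $h$-principle realizes these formal data by a Lagrangian immersion $f$ with the same end. We take $f$ self-transverse. It has finitely many double points.

We can arrange that their number is even. The monomorphism may be changed over a ball by any element of $\pi_3(U(3))$. The composition
\[
\pi_3(U(3))\longrightarrow\pi_3(SO(6))\longrightarrow\pi_3\big(SO(6)/SO(3)\big)=\Z/2
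\]
is onto, because $\pi_3(SO(6)/U(3))=\pi_3(\C P^3)=0$ and $\pi_2(SO(3))=0$. By the Whitney--Smale classification of immersions, the non-zero element of the last group changes the parity of the number of double points.

The image of $f$ lies in $\{\rho\le R\}$ for some $R$. The region $\{\rho>R\}$ contains arbitrarily large symplectic balls, by scaling. So (F4) gives an embedded Lagrangian disc with negative end $\Gamma$.

Move this disc up by the Liouville flow until its cylindrical part overlaps that of $F$, and glue the two along a common level. The result is an embedded Lagrangian $L\cong S^1\times S^2$. It is exact because $F$ is exact and $H^1(L;\R)\to H^1(F;\R)$ is injective.
\end{proof}

\begin{cor}\label{higher}
For every $m\ge0$, $SY_m$ contains a closed embedded exact Lagrangian $S^2\times T^{m+1}$.
\end{cor}

\begin{proof}
We use induction and the standard suspension along a figure eight. Write $\lambda$ for the Liouville form of $SY_m$ and $\ell_s$ for its flow. Let $L\subset SY_m$ be closed with $\lambda|_L=df$, and choose $s_1$ with $\ell_{s_1}(L)\cap L=\emptyset$. Choose $s:\R/\Z\to\R$ equal to $0$ on an interval $I_0$ around $0$, and to $s_1$ on an interval $I_1$ around $1/2$. The embedding
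\[
L\times\R/\Z\to SY_m\times T^*(\R/\Z),\qquad(x,u)\mapsto\big(\ell_{s(u)}x,\ u,\ v=(e^{s(u)})'f(x)\big)
\]
pulls $\lambda+v\,du$ back to $d(e^sf)$.

Take a figure eight in $\C$ of total area zero, with its double point at the parameters $0$ and $1/2$. Thicken it to a symplectic immersion $k:\R/\Z\times[-b,b]\to\C$. Then $k^*\lambda_\C-v\,du$ is exact. For small $b$, the only overlaps are between $u\in I_0$ and $u\in I_1$. Replacing $k$ by $\sqrt C\,k(u,v/C)$ makes $b$ as large as we like and keeps these properties.

Composing the suspension with $\mathrm{id}\times k$ gives an exact Lagrangian $L\times S^1$ in $SY_m\times\C=SY_{m+1}$. It is embedded because $L$ and $\ell_{s_1}(L)$ are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $m=n-2$. The Lagrangian of Corollary \ref{higher} lies over a relatively compact open subset of $Y_m$. Embed this subset into a closed weakly fillable manifold by Corollary \ref{tight}. The induced embedding of symplectizations preserves the Liouville forms.
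\end{proof}

\section{Rigidity away from $\{p=0\}$}

\begin{prop}\label{rigid}
Let $M\subset Y_m$ be open and put $M^\circ=M\setminus\{p=0\}$. Let $\Lambda\subset M^\circ$ be a closed connected Legendrian with a filling $\Delta\subset SM^\circ$. Then $d_\beta$ is non-degenerate on the isotopy class of $\Lambda$ in $M$, for every contact form $\beta$ on $M$ defining its contact structure.
\end{prop}

\begin{proof}
Suppose not. By the Rosen--Zhang dichotomy, $d_\beta$ vanishes on the class. Choose $\Lambda'$ in the class and an open set $O\subset M^\circ$ that meets $\Lambda$ but not $\Lambda'$.

Write $SM=((0,\infty)\times M,\ r\beta)$. After scaling, we may assume that $\Delta$ coincides with the cylinder over $\Lambda$ on $\{r\ge1/2\}$. Put $V=(1,2)\times O$. Fix a Lagrangian torus $K\subset V$ that meets $\Delta$ transversally in a non-empty set. For instance, take a small product torus in a Darboux chart in which $\Delta$ is the real subspace.

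Let $e$ be the infimum of
\[
\|G\|=\int_0^1(\max G_t-\min G_t)\,dt
\]
over compactly supported Hamiltonians $G$ on $SM$ with $\phi^1_G(K)\cap\Delta=\emptyset$. We show that $e=0$ and that $e>0$.

\medskip\noindent\emph{Step 1: $e=0$.}
Given $\eta>0$, choose a compactly supported contact Hamiltonian $H$ with $\int\max|H_t|\,dt<\eta$ whose time-one map takes $\Lambda$ to $\Lambda'$. Its flow lifts to the flow $\Phi_t$ of $rH_t$ on $SM$.

Let $\Delta_c$ be the image of $\Delta$ under $r\mapsto cr$. The map $\Phi_1$ changes $r$ by a bounded factor. So for small $c>0$,
\[
\Phi_1(\Delta_c)\subset\big((0,\infty)\times\Lambda'\big)\cup\{r<1\},
\]
and this set is disjoint from $V$. The isotopy from $\Delta$ to $\Delta_c$ is generated along the Lagrangians by multiples of the primitives of $r\beta$, which are compactly supported in $\{r\le1/2\}$. Hence $\Delta_c=k(\Delta)$ for a Hamiltonian diffeomorphism $k$ compactly supported in $\{r<1\}$.

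Choose $\chi:(0,\infty)\to[0,1]$ with $\chi=0$ for $r\le2$ and $\chi=1$ for $r\ge3$. Let $\Theta_t$ be the flow of $\chi(r)\,rH_t$. It is complete, since $H$ has compact support and $|\dot r|\le\mathrm{const}\cdot r$. The isotopy $\Theta_t^{-1}\Phi_t$ is generated by
\[
\big((1-\chi)\,rH_t\big)\circ\Theta_t ,
\]
whose absolute value is at most $3\max|H_t|$. The same bound holds for the Hamiltonians of $\Psi_t=k^{-1}\Theta_t^{-1}\Phi_tk$ and of $\Psi_t^{-1}$.

Both $k$ and $\Theta_1$ fix $V$ pointwise. Therefore $\Psi_1(\Delta)\cap V=\emptyset$, and so $\Psi_1^{-1}(K)\cap\Delta=\emptyset$. Cutting off the Hamiltonian of $\Psi_t^{-1}$ outside a neighbourhood of the trace of $K$ gives $e\le6\eta$. Thus $e=0$.

\medskip\noindent\emph{Step 2: passing to the deformed manifold.}
Regard $SM$ as an open subset of $E\times\C^m$. Choose $c_0>0$ with $K\cup\Delta\subset\{|p|>2c_0\}$. Fix a $d\lambda_0$-compatible almost complex structure $J_0$ on $T^*S^2$ that is Liouville invariant on $\{|p|\ge c_0\}$. Through the chart $E_2$, both Lagrangians lie in
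\[
U=\{|p|>c_0\}\times\C^{m+1},
\]
which we equip with $d\lambda_0+d\lambda_\C$ and $J_0\oplus i$. These data do not depend on any of the choices below.

Let $G$ be compactly supported with $\phi^1_G(K)\cap\Delta=\emptyset$. Choose $\eps<c_0$ such that $G$ is supported in $E^\eps\times\C^m$, and apply Proposition \ref{magnetic}. Since $K$ is compact and $\Delta$ is closed, for small $\delta$ the flow of $G$ for the form deformed by $\delta\sigma$ still moves $K$ off $\Delta$. Use $j\times\mathrm{id}$ to transfer $G$ to
\[
Z=(T^*S^2\times\C^{m+1},\ \omega_\delta+d\lambda_\C).
\]
This changes neither $\|G\|$ nor the Lagrangians $K,\Delta\subset U$.

Choose an $\omega_\delta$-compatible $J_1$ on $T^*S^2$ that equals $J_0$ on $\{|p|\ge\eps\}$ and is generic on $\{|p|<\eps\}$. Every non-constant $J_1$-holomorphic sphere meets $\{|p|<\eps\}$, because $\omega_\delta=d\lambda_0$ elsewhere. So all simple spheres are regular. In real dimension $4$ with $c_1=0$, their unparametrized moduli spaces have dimension $-2$, so there are none. Thus $J=J_1\oplus i$ is a geometrically bounded almost complex structure on $Z$ without non-constant holomorphic spheres.

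The Lagrangian $\Delta$ is properly embedded in $Z$. It has bounded geometry, because outside a compact set it is invariant under the forward Liouville flow of $U$, which acts by homotheties. Moreover $U$ contains a neighbourhood of $K\cup\Delta$ of uniform size.

Consider a non-constant $J$-holomorphic disc with boundary on $K$ or on $\Delta$, or a non-constant finite-energy $J$-holomorphic strip with boundary on $(K,\Delta)$. It must leave a ball of a fixed small radius centred at one of its boundary points (for a disc) or asymptotic points (for a strip). Otherwise its area would vanish by Stokes' theorem. By the monotonicity lemma \cite{Sik}, its area is at least a constant $\hbar>0$. This constant depends only on the data in $U$, and not on $G$, $\eps$, $\delta$ or $J_1$.

\medskip\noindent\emph{Step 3: $\|G\|\ge\hbar$.}
This is the standard continuation argument of Chekanov and Oh \cite{Che98,Oh}, in the form used by Usher \cite{Ush} for two Lagrangians. Suppose that $\|G\|<\hbar$, and fix $x\in K\cap\Delta$. Choose a smooth family of compactly supported functions $b_R:\R\to[0,1]$, $R\ge0$, each first non-decreasing and then non-increasing, with $b_0=0$ and with $b_R=1$ on $[-R,R]$ for $R\ge1$. Consider the solutions $u:\R\times[0,1]\to Z$ of
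\[
\partial_su+J\big(\partial_tu-b_R(s)X_{G_t}(u)\big)=0,\qquad u(s,0)\in K,\quad u(s,1)\in\Delta,
\]
that converge to $x$ at both ends and are homotopic to the constant strip.

Their energy is at most $\|G\|<\hbar$. Bounded geometry confines them to a compact set. By Step 2 there is no bubbling, and for bounded $R$ there is no breaking. So the space of solutions over any compact interval of parameters is compact. For $R=0$ the only solution is the constant strip, which is regular of index $0$. By the usual mod $2$ cobordism argument, solutions exist for all $R$.

As $R\to\infty$, the energy bound gives $s_R\in[-R,R]$ with $\int_0^1|\partial_tu-X_{G_t}(u)|^2(s_R,t)\,dt\to0$. A subsequence of the paths $u(s_R,\cdot)$ converges to a Hamiltonian chord of $G$ from $K$ to $\Delta$. This contradicts $\phi_G^1(K)\cap\Delta=\emptyset$.

Hence $e\ge\hbar>0$, which contradicts Step 1.
\end{proof}

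\begin{proof}[Proof of Theorem \ref{A}]
Put $m=n-3$ and $X=SY_m$. It has dimension $2n$ and complete Liouville flow. With $v=1/r$, the contact form on $M=X\times\R$ is
\[
dz+r\alpha_m=r(\alpha_m+v\,dz).
\]
The Reeb flow $\mathcal R_s$ of $\alpha_m$ is that of the closed manifold $Y$, so it is complete. The map
\[
(r,y,z)\longmapsto\big(\mathcal R_{vz/2}(y),\ v+iz\big)\in Y_m\times\C
\]
pulls $\alpha_m+\lambda_\C$ back to $\alpha_m+v\,dz$. It therefore identifies $M$ with an open contact submanifold of $Y_{m+1}$.

Part (i) now follows from Corollary \ref{tight}. Part (ii) follows from (N), applied to the Lagrangian of Corollary \ref{higher}. For (iii), place the standard unknot in a small Darboux ball disjoint from the codimension two submanifold $\{p=0\}$. By (F2a) it has a filling in the symplectization of that ball, so Proposition \ref{rigid} applies.
\end{proof}

\section{Proof of Nakamura's conjecture}

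The lift of a short Lagrangian isotopy ends at a Legendrian whose height in the $z$-direction is not controlled. The proof of (N) in \cite{Nak} handles this using a continuous family of short isotopies supplied by the Liouville flow. We instead use a displacement trick in the spirit of \cite{Che00,Ush}, for which the height is irrelevant.

\begin{proof}[Proof of Theorem \ref{C}]
Let $\Lambda$ be a lift of $L$, and put $\alpha=dz+\lambda$. Let $\mathcal G$ be the group of time-one maps of compactly supported contact isotopies of $X\times\R$. For $g\in\mathcal G$ write $g^*\alpha=f\alpha$ and $C_g=\max f$. Conjugating isotopies by $g$ gives
\[
d_\alpha(g\Lambda_0,g\Lambda_1)\le C_g\,d_\alpha(\Lambda_0,\Lambda_1).
\]
Consequently $\mathcal N=\{g\in\mathcal G:d_\alpha(\Lambda,g\Lambda)=0\}$ is a subgroup.

Every point of $X$ has an open neighbourhood $V$ that is disjoint from some Hamiltonian image $L'$ of $L$. By hypothesis, for every $\eta>0$ there is a compactly supported Hamiltonian $H$ with $\int\max|H_t|\,dt<\eta$ whose time-one map takes $L$ to $L'$. The pullback of $H$ to $X\times\R$ generates a contact isotopy covering the Hamiltonian one. Cutting it off away from the trace of $\Lambda$, we obtain a lift $\Lambda_\eta$ of $L'$ with $d_\alpha(\Lambda,\Lambda_\eta)<\eta$.

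Let $g$ be generated by a contact Hamiltonian compactly supported in $V\times\R$. Then $g\Lambda_\eta=\Lambda_\eta$ for every $\eta$, so
\[
d_\alpha(\Lambda,g\Lambda)\le d_\alpha(\Lambda,\Lambda_\eta)+d_\alpha(g\Lambda_\eta,g\Lambda)\le(1+C_g)\,\eta .
\]
Letting $\eta\to0$ gives $g\in\mathcal N$. The sets $V\times\R$ cover $X\times\R$. By the contact fragmentation lemma \cite{Ban}, $\mathcal G$ is generated by time-one maps of isotopies supported in the members of any open cover. Hence $\mathcal N=\mathcal G$.
\end{proof}

\end{document}
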